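\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,times}
\numberwithin{equation}{section}
\def\1{{\bf 1}}
\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\CC{{\mathcal{C}}}
\def\A{{\mathcal{A}}}
\def\E{{\mathcal{E}}}
\def\T{{\mathcal{T}}}
\def\FF{{\mathfrak{F}}}
\def\mm{{\mathfrak{m}}}
\def\Mb{\overline{M}}
\def\db{\bar\partial}
\DeclareMathOperator{\Hom}{Hom}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\title{Braided Hopf actions on vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite ribbon category contains a simple vertex operator algebra of CFT type in which all indecomposable projective objects occur. Thus every finite-dimensional Hopf algebra acts faithfully on a simple vertex operator algebra, once locality is governed by an $R$-matrix. We then show that every ribbon fusion category, unitary or not, is a vertex tensor category of modules for an ordinary simple vertex operator algebra. Both results rest on a vanishing theorem on $\Mb_{0,n}$, uniform in $n$, for flat bundles that need be neither unitary nor semisimple.
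\end{abstract}

\section{Introduction}

Hopf actions on vertex operator algebras were introduced by Dong and Wang \cite{DW} and extended to vertex algebras by Dong, Ren and Yang \cite{DRY}. The latter paper poses two problems: to find the Hopf algebras that can act, and to describe the fixed point subalgebra and its modules. Its answer to the first problem is restrictive. Among finite-dimensional Hopf algebras, only group algebras act inner faithfully on a simple vertex algebra of countable dimension. The cause is locality, which forces the flip of $V\otimes V$ to commute with the action. A Hopf algebra that is not cocommutative can therefore act only if the flip is replaced by a braiding. We show that there is no further obstruction.

The second problem then becomes a form of the reconstruction problem. The fixed points of a braided action form an ordinary vertex operator algebra, and the multiplicity spaces should reproduce the representation category of the Hopf algebra. The reconstruction conjecture asks for every modular fusion category to be the module category of a rational vertex operator algebra; see \cite{CGY}. Realizations are known for twisted doubles of finite groups \cite{EG}, for many categories of Lie type \cite{CGY,DLRW} and for the Haagerup center (see \cite{DJX}). Modular subcategories, and an obstruction coming from the ribbon structure, are studied in \cite{O}. These constructions start from known vertex operator algebras and treat one family at a time. Ours starts from the category.

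Our first main result concerns vertex operator algebras in a category (Definition \ref{def-voa}).

\begin{theorem}\label{main1}
Let $\CC$ be a finite ribbon category and let $c>1$ be real. There is a simple self-dual vertex operator algebra $\A$ of CFT type in $\CC$, of central charge $c$, which has every indecomposable projective object of $\CC$ as a direct summand.
\end{theorem}

The second is a Schur-Weyl type duality which also determines the fusion rules. Put $V=\Hom(\1,\A)$ and $M_X=\Hom(X,\A)$.

\begin{theorem}\label{main2}
If $\CC$ is a ribbon fusion category, then $\A$ can be chosen with the following properties.
\begin{enumerate}[{(1)}]
\item $V$ is a simple self-dual vertex operator algebra of CFT type. The $M_X$, for simple $X$, are inequivalent irreducible ordinary $V$-modules.
\item The space of all intertwining operators of type $\binom{M_Z}{M_X\,M_Y}$ is $\Hom(Z,X\otimes Y)$.
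\item The finite direct sums of the $M_X$ form a vertex tensor category which is ribbon equivalent to $\CC$.
\end{enumerate}
\end{theorem}

No unitarity is assumed. Theorem \ref{main2} covers every modular fusion category, with any of its ribbon structures, and the double of every semisimple Hopf algebra. It does not prove the reconstruction conjecture: we do not claim that $V$ is rational, $C_2$-cofinite or unitary, and tensor products in (3) are taken within the indicated category, as in \cite{HLZ}. For non-semisimple $\CC$ we do not claim that $V$ is simple.

We construct the correlation functions of $\A$ by induction. Each step is an interpolation problem on $\Mb_{0,n}$, whose obstruction lies in the first cohomology of a twisted flat bundle. The conformal weights are fixed while $n$ tends to infinity, so we need a vanishing theorem with a bound independent of $n$. For unitary monodromy such a bound is classical. In general there is no flat metric, and the rank of the bundle grows exponentially. Theorem \ref{vanish} gives a uniform bound for every finite ribbon category. Its proof solves the $\db$-equation on Teichm\"uller space, with a weight built from short graphs on the surface, and descends by Poincar\'e series.

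The closest earlier work is that of Roitman \cite{R}, who built vertex algebras with a given Griess algebra from rational functions with prescribed poles. There is no monodromy in \cite{R}, and finite-dimensionality of the weight spaces is left as a conjecture. The description of braided structures by multivalued correlation functions is that of Huang \cite{H}. Our coloured graphs are the string-nets of Levin and Wen \cite{LW}. The bound for quantum invariants by volume in \cite{DK} suggested our weight, and the correction for short geodesics follows McMullen \cite{Mc}. Testing nefness on boundary strata is a method of \cite{KM,F}.

Section 2 fixes the definitions. Section 3 proves the vanishing theorem, and Section 4 turns it into an interpolation theorem. Theorem \ref{main1} is proved in Section 5. Section 6 contains the proof of Theorem \ref{main2} and two applications.

\section{Preliminaries}

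The ground field is $\C$.

\subsection{Ribbon categories}

Let $\CC$ be a finite ribbon category \cite{EGNO}, taken to be strict, with braiding $\tau$ and twist $\theta$. Projective objects are closed under duals and under tensoring with any object. The twist is quasi-unipotent \cite{E}. For $d\in\Q$, let $\CC^{(d)}$ be the full subcategory on which $e^{-2\pi id}\theta$ is unipotent. On it we have the natural endomorphism
$$h=d+\tfrac1{2\pi i}\log(e^{-2\pi id}\theta).$$
A {\em label} of weight $d$ is a pair $(X,d)$ with $X\in\CC^{(d)}$.

\subsection{Vertex operator algebras in a category}

\begin{definition}\label{def-voa}
A {\em vertex operator algebra of CFT type in $\CC$} consists of a graded object $\A=\bigoplus_{d\geq0}\A_d$ with $\A_d\in\CC^{(d)}$ and $\A_0=\1$, a morphism $\omega:\1\to\A_2$, and a series $Y(z)$ in rational powers of $z$ and in $\log z$ whose coefficients are morphisms $\A\otimes\A\to\A$. We require the following.
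\begin{enumerate}[{(1)}]
\item The vacuum, Virasoro and $L(-1)$-derivative axioms hold, and $L(0)=h$ on $\A_d$.
\item The series $Y(z_1)(1\otimes Y(z_2))$ and $Y(z_2)(Y(z_1-z_2)\otimes1)$ converge componentwise, on $|z_1|>|z_2|>0$ and $|z_2|>|z_1-z_2|>0$ respectively, to the same multivalued function of moderate growth.
\item Exchanging $z_1$ and $z_2$ by a counterclockwise half-turn composes this function with $\tau\otimes1$.
\end{enumerate}
It is {\em simple} if it has no nonzero proper ideal, and {\em self-dual} if it has a nondegenerate invariant pairing.
\end{definition}

\begin{example}
For vector spaces this is the usual notion \cite{FHL}. If $\CC$ is the category of finite-dimensional modules of a ribbon Hopf algebra $H$ with $R$-matrix $\mathcal R$, then $\A$ is an $H$-module and
\begin{equation}\label{hopf}
x(Y(u,z)v)=\sum Y(x_1u,z)x_2v\qquad(x\in H),
\end{equation}
exactly as in \cite{DW,DRY}. Locality is replaced by the rule that $Y(u,z_1)Y(v,z_2)$ continues to $\sum Y(\mathcal R^{(2)}v,z_2)Y(\mathcal R^{(1)}u,z_1)$.
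\end{example}

For $f:Z\to X\otimes Y$, $a\in M_X$ and $b\in M_Y$, put
\begin{equation}\label{intertw}
\mathcal Y_f(a,z)b=Y(z)\circ(a\otimes b)\circ f .
\end{equation}
The unit object braids trivially, so a correlation function is rational in the position of a vector of $V$. By the duality formulation of the Jacobi identity \cite{FHL}, $V$ is a vertex operator algebra, the $M_X$ are $V$-modules (ordinary ones if $\CC$ is semisimple), and the $\mathcal Y_f$ are intertwining operators.

\subsection{Blocks}

Let $A$ be a set with $n\geq4$ elements, and write $\Mb=\Mb_{0,A}$. Its boundary divisors $D_S=D_{S^c}$ are indexed by the {\em splits}, that is, the partitions $A=S\sqcup S^c$ with $|S|,|S^c|\geq2$. The cotangent classes $\psi_i$ are nef, the class $\kappa=K_{\Mb}+\sum D_S=\sum\psi_i-\sum D_S$ is ample \cite{KM}, and
\begin{equation}\label{keel}
\psi_i+\psi_j=\sum_{i\in S,\ j\notin S}D_S .
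\end{equation}
For a real function $w$ on the nonempty proper subsets of $A$ with $w(S)=w(S^c)$, put
$$[w]=\sum_iw(\{i\})\psi_i-\sum_{\text{splits}}w(S)D_S .$$

Give each $i\in A$ a label $(X_i,d_i)$. The spaces $\Hom(\bigotimes X_i,\1)$ form a local system on the moduli space of pointed spheres with nonzero tangent vectors \cite{BK,L}. Half-turns act by $\tau$, and the Dehn twist around $S$ acts by the twist of $X_S=\bigotimes_{i\in S}X_i$. A {\em block} is a holomorphic section of moderate growth which is homogeneous of degree $h$ in each tangent vector. In an affine coordinate it is a multivalued function $F(z)$, with monodromy given by the braiding, which is killed by
$$\sum_i\big(z_i^{k+1}\partial_i+(k+1)z_i^kh_{X_i}\big),\qquad k=-1,0,1 .$$
This description makes sense for all $n\geq0$.

Scale the points of $S$ towards a centre by a factor $q$, which is a local equation of $D_S$. A block then has a convergent expansion in $q$. Its term of {\em weight} $d$ is a function of the remaining variables composed with $q^h$ on the $\CC^{(d)}$-component of $X_S$. The block has {\em order} $\geq w$ along $S$ if only weights $d\geq w$ occur. When $w(\{i\})=d_i$, let $\E(w)$ be the sheaf on $\Mb$ of local blocks of order $\geq w(S)$ along every split $S$. This is a Deligne extension \cite{De}. It is locally free and is an exact functor of the local system.

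\section{A uniform vanishing theorem}

This section is devoted to the following result.

\begin{theorem}\label{vanish}
There is an integer $K\geq0$, depending only on $\CC$, such that for every labelled set $A$ we have $H^1(\Mb,\E(w))=0$ whenever $[w]-K\kappa$ is ample.
\end{theorem}

The constants implied by $\lesssim$ depend only on $\CC$. Those implied by $\lesssim_n$ and $o(\cdot)$ may also depend on the labelled set.

Each $X_i$ is a quotient of a projective object. So every composition factor of our local system occurs in $\Hom(\bigotimes P_i,\1)$ for some indecomposable projectives $P_i$. It then occurs in the quotient $E$ of this space by the nilpotent parts of the twists $\theta_{P_i}$. It suffices to treat the subquotients of $E$.

Choose real $m_{ij}=m_{ji}$ with $\sum_{j\ne i}m_{ij}=2d_i$, and multiply all sections by $\prod_{i<j}(z_i-z_j)^{m_{ij}}$. This reduces us to the case $d_i=0$. It leaves $[w]$ unchanged, by (\ref{keel}), and changes the monodromy only by scalars of modulus one. We thus have a representation $\rho$ of $\Gamma=\pi_1(M_{0,A})$ on $E$. Let $\T$ be the Teichm\"uller space, the universal cover of $M_{0,A}$.

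\subsection{Nets}

A {\em net} is a finite connected piecewise smooth graph $G$ in the sphere, with vertices of valence at most three, which contains the marked points as univalent vertices. The {\em colours} are $\1$ and the indecomposable projectives. Fix norms on the finitely many spaces of invariants of at most three colours.

Colour the edges of $G$, giving $P_i$ to the edge ending at $i$, and put a morphism of norm at most one at each unmarked vertex. Continue the edges at the marked points radially into the ball. The resulting ribbon graph has a value in $E$, which is well defined up to a scalar of modulus one. These values span $E$: colour a subtree joining the marked points by projectives, and all other edges by $\1$. Their absolutely convex hull is the unit ball of a norm $\|\cdot\|_G$, which depends only on the isotopy class of $G$.

Let $\Omega$ be a disc containing at most one marked point, or an annulus containing none. Suppose that $\partial\Omega$ meets $G$ transversally in $N$ points and that $\Omega$ contains $N'$ vertices. Let $\alpha$ be an arc in $\Omega$ joining the two boundary circles, or joining the boundary to the marked point; in an unmarked disc $\alpha$ is empty. Remove a small gap from each boundary circle to get the {\em boundary paths}. Let $G'$ be the net obtained by replacing $G\cap\Omega$ by $\alpha$ and the boundary paths.

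\begin{lemma}\label{surgery}
There are constants $C_0\geq2$ and $r$, depending only on $\CC$, such that
$$\|e\|_{G'}\leq C_0^{N+N'+1}(1+m)^r\|e\|_G\qquad(e\in E).$$
Here $m=0$ unless $\Omega$ is an annulus with at least two marked points on each side. In that case $m$ is the largest absolute winding number, relative to $\alpha$, of an embedded arc that crosses $\Omega$ inside $G\cup\alpha\cup\partial\Omega$.
\end{lemma}

\begin{proof}
There are finitely many colours, and a tensor product of two colours is a direct sum of colours. Hence a fixed local move, such as rebracketing at an edge, removing a bubble or resolving a crossing, rewrites a coloured graph as a linear combination of coloured graphs whose coefficients have bounded absolute sum. We pass from $G$ to $G'$ by $O(N+N'+1)$ such moves.

Let $\Omega$ be an unmarked disc. Add the boundary path with colour $\1$. The graph in $\Omega$ is now connected, and we choose a spanning tree containing the path. A {\em comb} is a path with one further edge, a tooth, at each vertex. Visit the vertices of the tree one at a time, keeping the part already visited in the form of a comb. Each vertex is absorbed by one local move. The edges outside the tree are then disjoint arcs joining pairs of teeth. Taken innermost first, each of them joins adjacent teeth and is removed by a local move. What remains is a colouring of $G'$.

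Let $\Omega$ be an annulus. Add both boundary paths and, if needed for connectedness, a piece of $\alpha$. Take a spanning tree containing both paths and proceed as before. Only the edges that go round the annulus remain. By at most $N$ rebracketings, we make the teeth on the inner circle hang from a single edge. The strands of the marked points run into the ball, so an edge going round the annulus can be lifted over the inner disc. It then crosses only that single edge and is removed by a local move.

We arrive at $G'$, except that the edge between the two circles may wind relative to $\alpha$. Unwinding it $k$ times inserts $\theta^{\pm k}$ on that edge, and $\|\theta^{\pm k}\|\lesssim(1+k)^r$ on the colours. If one side contains at most one marked point, unwinding acts on $E$ by a scalar of modulus one. A marked disc is treated as an annulus of this kind.
\end{proof}

\subsection{The weight}

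For $x\in\T$, give the sphere the hyperbolic metric $\Sigma_x$ with cone angle $2\pi/3$ at the marked points. Its mod $3$ homology cover is a smooth closed surface, so the standard facts of Teichm\"uller theory apply \cite{IT}. Tangent vectors to $\T$ are harmonic Beltrami differentials $\mu$, and the Weil--Petersson form $\omega_{WP}$ has norm $\|\mu\|^2=\int_{\Sigma_x}|\mu|^2$.

By \cite{W1}, the Weil--Petersson form on $\Mb_g$ is a closed positive current with continuous potentials, whose class is a universal multiple of $\kappa_1$. The canonical class of our cover is pulled back from $K+\frac23\sum p_i$ on the sphere. Integrating its square over the fibre shows that $\omega_{WP}$ has continuous potentials on $\Mb$, and that its class is a universal multiple of $\kappa-\frac19\sum\psi_i$.

Let $\iota(p)$ be the minimum of $1$ and the least displacement of a lift of $p$ by a hyperbolic element. It varies by a bounded factor on balls of bounded radius. There are no elements of order two. So the Margulis lemma gives a universal $\varepsilon>0$ such that almost every ball of radius at most $2\varepsilon$ is a region $\Omega$ as in Lemma \ref{surgery}.

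For a net $G$ on $\Sigma_x$, define the measure
$$\mm_G=K_1\cdot(\text{length})+K_2\cdot(\text{number of vertices}).$$
Call $G$ {\em sparse} if $\mm_G(B(p,\varepsilon))\leq K_3\,\iota(p)^{-1/2}$ for all $p$. Fix a net $G_0$, and put
\begin{equation}\label{phi1}
\|G\|=\sup_{e\ne0}\frac{\|e\|_G}{\|e\|_{G_0}},\qquad \varphi_1(x)=\inf_G\big(\log\|G\|+\mm_G(\Sigma_x)\big).
\end{equation}

\begin{lemma}\label{sparse}
The constants $K_1,K_2,K_3$ can be chosen, depending only on $\CC$, so that the infimum in (\ref{phi1}) may be taken over sparse nets.
\end{lemma}

\begin{proof}
Take $K_2=2\log C_0$. Suppose $G$ is not sparse. Choose $p$ so that, with $M=\mm_G(B(p,\varepsilon))$, the number $M\iota(p)^{1/2}$ exceeds $K_3$ and is at least half of its supremum over $p$. Then $\mm_G(B(p,2\varepsilon))\lesssim M$. By the coarea formula, some $\Omega=B(p,t)$ with $\varepsilon<t<2\varepsilon$ has $N\lesssim M/K_1$.

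Apply Lemma \ref{surgery} with a short arc $\alpha$. We have $m\lesssim(1+M)/\iota(p)$. In $\Omega$ the new net has bounded length and $N+O(1)$ vertices. So both $\mm_G(\Sigma_x)$ and $\log\|G\|+\mm_G(\Sigma_x)$ change by at most
$$-\tfrac12M+O\big(M/K_1+K_1+\log(M/\iota(p))\big).$$
Choose $K_1$ large, and then $K_3$ large. Since $M>K_3\iota(p)^{-1/2}$, both quantities drop by at least $1$. The first is nonnegative, so repeating the procedure ends with a sparse net.
\end{proof}

Let $|\sigma_S|<1/e$ be smooth norms of the canonical sections of the divisors $D_S$, and put $R=1-\sum\log|\sigma_S|$. Let $\omega_P$ be a K\"ahler form of Poincar\'e type on $M_{0,A}$, with volume form $dV$. Cover $\Mb$ by finitely many polydiscs whose coordinates are cross-ratios, cut them into sectors along the boundary, and lift each sector to $\T$. Let $\FF$ be the union of these lifts. The sectors are semialgebraic, so only finitely many translates of $\FF$ meet $\FF$.

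For $x\in\FF$, the surface $\Sigma_x$ consists of a part of bounded geometry and at most $n$ collars. The twisting in each collar is bounded, and the length $\ell$ of its core satisfies $1/\ell\lesssim_nR$ \cite{W3}.

\begin{lemma}\label{growth}
For each $g\in\Gamma$, the function $\varphi_1\circ g-\varphi_1$ is bounded on $\T$. For $x\in\FF$, and uniformly in $g$,
$$\varphi_1(x)\leq o(R),\qquad \varphi_1(gx)\geq\log\|\rho(g)^{-1}\|-o(R).$$
\end{lemma}

\begin{proof}
The first assertion follows from $\|e\|_{gG}=\|\rho(g)^{-1}e\|_G$. The upper bound holds because $G_0$ can be drawn on $\Sigma_x$ with length $\lesssim_n1+\log R$. For the lower bound, it suffices by Lemma \ref{sparse} to prove $\|e\|_{G_0}\leq e^{o(R)}\|e\|_G$ for every net $G$ that is sparse on $\Sigma_x$.

Such a net has total mass $\lesssim_nR^{1/2}$. Fix disjoint arcs from the marked points to a base point. Draw them with bounded length outside the collars and running straight across each collar. Apply Lemma \ref{surgery} to each collar, with $\alpha$ parallel to these arcs. Here $N+N'\lesssim_nR^{1/2}$ and $m\lesssim_nR^{3/2}$, so the cost is $e^{o(R)}$.

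After a small generic displacement of the arcs, the new net meets them in $\lesssim_nR^{1/2}$ points. Push the radial strands along the arcs, underneath the net. A colouring then becomes a plane diagram with $\lesssim_nR^{1/2}$ vertices and crossings. By the disc case of the proof of Lemma \ref{surgery}, its value has norm $e^{o(R)}$.
\end{proof}

Fix a large universal constant $u_0$. Let $f$ be a smooth nonincreasing function with $f(u)=0$ for $u\leq u_0$ and $f(u)=-\sqrt u$ for $u\geq2u_0$. Put $\vartheta_0=\sum_\gamma f(1/\ell_\gamma)$, where $\gamma$ runs over the simple closed geodesics. This function is $\Gamma$-invariant and is $o(R)$.

\begin{lemma}\label{hessian}
The function $\varphi_1$ is continuous. There are constants $K_4,K_5$, depending only on $\CC$, such that $i\partial\db(K_4\vartheta_0-\varphi_1)\geq-K_5\,\omega_{WP}$ as currents.
\end{lemma}

\begin{proof}
Let $G$ be sparse on $\Sigma_x$. Keep $G$ fixed and deform the surface by $t\mu$. The hyperbolic metric becomes $e^{a_t}|dz+t\mu\,d\bar z|^2$ times the original density. By the formulas of Ahlfors and Wolpert \cite{W2}, $a_t=O(|t|^2)$, and at $t=0$
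$$\partial_t\partial_{\bar t}\,a_t=b:=2(\square+2)^{-1}|\mu|^2,$$
where $\square\geq0$ is the Laplacian. So the complex Hessian of the length of $G$ is $\int_G(\frac14|\mu|^2+\frac12b)$. We have $b\geq0$ and $\square b\leq2|\mu|^2$. The mean value inequality in the universal cover, together with sparseness, therefore gives
$$\int_G(|\mu|^2+b)\lesssim\int_{\Sigma_x}\iota^{-3/2}(|\mu|^2+b).$$

In a collar, let $s$ be the distance to the core. Then $\iota$ is comparable to $\ell\cosh s$, and
$$(\square+2)\cosh^{-3/2}s\geq\tfrac54\cosh^{-3/2}s.$$
Cut off $(\ell\cosh s)^{-3/2}$ at the ends of each collar, and add a large constant. This gives a function $W$ comparable to $\iota^{-3/2}$ with $(\square+2)W\geq W$. Hence $\int Wb\leq2\int W|\mu|^2$.

Write a collar as part of the cylinder $\C/\Z$, and split the quadratic differential of $\mu$ into its constant Fourier mode and the rest. The rest decays exponentially in the flat distance from the ends of the collar. Its contribution to $\int W|\mu|^2$ is therefore $\lesssim\int|\mu|^2$, taken over the collar. The constant mode contributes to $\mu$ a term of modulus $\mu_0/\cosh^2s$, and by Gardiner's formula $\mu_0$ is a universal multiple of $|\partial\ell(\mu)|/\ell$. Put $u_\gamma=1/\ell_\gamma$. Altogether, the complex Hessian of $\mm_G(\Sigma_x)$ is
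\begin{equation}\label{hess}
\lesssim\|\mu\|^2+\sum_{u_\gamma\geq2u_0}u_\gamma^{-3/2}|\partial u_\gamma(\mu)|^2 .
\end{equation}

Next, $u_\gamma$ is plurisuperharmonic. Indeed, let $\lambda(y)$ be the complex length of $\gamma$ in the quasi-Fuchsian group uniformizing $y$ and $\bar x$. The two annular covers embed disjointly in the quotient torus. This gives Bers' inequality $u_\gamma(y)+u_\gamma(x)\leq2\,{\rm Re}(1/\lambda(y))$, with equality at $y=x$.

Since $f'\leq0$, the Hessian of $f(u_\gamma)$ is at least $f''(u_\gamma)|\partial u_\gamma|^2$. For $u_\gamma\geq2u_0$ this is $\frac14u_\gamma^{-3/2}|\partial u_\gamma|^2$. For $u_0\leq u_\gamma\leq2u_0$, Gardiner's formula bounds $|\partial u_\gamma(\mu)|^2$ by a constant times the integral of $|\mu|^2$ over the collar. The collars are disjoint. Thus (\ref{hess}) is at most the Hessian of $K_4\vartheta_0$ plus $K_5\|\mu\|^2$.

Finally, the masses of sparse nets are locally bounded in $x$. So the functions $y\mapsto\mm_G(\Sigma_y)$, for $G$ sparse at $x$, have uniformly bounded derivatives near $x$. It follows that $\varphi_1$ is continuous. Applied to a minimizing sequence at $x$, the estimate above bounds the circular means of $\varphi_1$ about $x$ up to an error $o(\text{radius}^2)$. The Blaschke--Privalov criterion for subharmonicity completes the proof.
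\end{proof}

We need a second weight to make sums over $\Gamma$ converge.

\begin{lemma}\label{phi2}
There is a continuous function $\varphi_2$ on $\T$ with the following properties. The function $\log(e^{-\varphi_2}dV)$ is plurisubharmonic, and $\int_\T e^{-\varphi_2}dV<\infty$. Each $\varphi_2\circ g-\varphi_2$ is bounded, and $\varphi_2\leq o(R)$ on $\FF$.
\end{lemma}

\begin{proof}
The Bers embedding centred at $x$, followed by a linear map, embeds $\T$ in $\C^{n-3}$. The point $x$ goes to $0$, and the image contains the unit ball and lies in a ball of radius $\lesssim_n1$ \cite{IT}. Let $\zeta_x$ be the pullback of the standard holomorphic volume form. Then $\int_\T|\zeta_x|^2\lesssim_n1$.

Cross-ratios map $\T$ holomorphically to the thrice-punctured sphere. By the Schwarz lemma, $dV\lesssim_n|\zeta_x|^2$ on the preimage of the ball of radius $\frac12$. By Cauchy's estimate, this preimage contains an $\omega_P$-ball about $x$ whose radius is independent of $x$. Cover $\FF$ by such balls, with centres $x_1,x_2,\dots$ ordered by $R$, in such a way that $O((\log t)^{n-3})$ centres have $R\leq t$. Let $|g|$ be a word length on $\Gamma$, and choose $\delta>0$ with $\sum_g\delta^{|g|}<\infty$. Then
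$$e^{-\varphi_2}dV=\sum_{j,g}j^{-2}\delta^{|g|}\,|g^*\zeta_{x_j}|^2$$
has all the required properties.
\end{proof}

\subsection{Proof of the vanishing theorem}

We use the theorem of H\"ormander and Demailly \cite{D} in the following form. Let a Stein manifold carry a K\"ahler form $\omega_P$, and let a line bundle have a continuous metric whose curvature current is at least a positive multiple of $\omega_P$. Then the $L^2$ $\db$-complex of forms of top holomorphic degree with values in this bundle is exact in positive degrees.

Let $E'$ be a subquotient of $E$. Put $s=\prod|\sigma_S|^{w(S)}$, and take $\eta>0$ small. Let $\mathcal D^q$ be the space of $E'$-valued $(0,q)$-forms $u$ on $\T$ such that $u$ and $\db u$ have finite norm
$$\|u\|^2=\int_\T|u|^2\,s^{-2}e^{-2\eta R}\,e^{2\varphi_1+\varphi_2-\vartheta}\,dV .$$
Here $E'$ has a constant metric, and $\vartheta=o(R)$ is an invariant function which we now choose.

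Regard $u$ as a form of top holomorphic degree with values in the anticanonical bundle. Up to a factor $e^{o(R)}$, the form $dV$ is a smooth metric on the dual of $K_{\Mb}+\sum D_S$. By Lemmas \ref{hessian} and \ref{phi2}, we can choose $\vartheta$ so that the curvature is at least a smooth form in the class
$$[w]+\eta\sum D_S-2\kappa-K_6\Big(\kappa-\tfrac19\sum\psi_i\Big),$$
where $K_6$ depends only on $\CC$. For this, $\vartheta$ includes $2K_4\vartheta_0$ and a continuous potential for $\omega_{WP}$. Take an integer $K\geq K_6+2$. The class is then ample for small $\eta$. Add to $\vartheta$ a smooth function and a small multiple of $-\sum\log(-\log|\sigma_S|)$. The curvature now dominates a positive multiple of $\omega_P$, so $\mathcal D^\bullet$ is exact in positive degrees.

By Lemmas \ref{growth} and \ref{phi2}, $\Gamma$ acts on $\mathcal D^\bullet$ by $(gu)(x)=\rho(g)u(g^{-1}x)$. The same lemmas and the Cauchy--Schwarz inequality show that the Poincar\'e series $\Pi u=\sum_ggu$ converges, with
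\begin{equation}\label{L1}
\int_\FF|\Pi u|\,s^{-1}e^{-2\eta R}\,dV<\infty .
\end{equation}

Let $\mathcal B^q$ consist of the smooth forms $u$ which are supported in finitely many translates of $\FF$, and for which $u$ and $\db u$ are $O(se^{\eta'R})$ for every $\eta'>0$. Then $\mathcal B^\bullet\subset\mathcal D^\bullet$. Choose a bounded smooth function $\chi$ supported in $\FF$, with $\sum_g\chi\circ g=1$ and with $|d\chi|$ bounded by a power of $R$. The identity $u=\sum_gg(\chi\cdot g^{-1}u)$ is a finite sum. It shows that $\mathcal B^q$ is a projective $\C[\Gamma]$-module, and that $u$ vanishes in the coinvariants of $\mathcal B^q$ if $\Pi u=0$. By descending induction on $q$, we obtain $\Gamma$-linear maps $\mathsf k:\mathcal B^q\to\mathcal D^{q-1}$ with
$$\db\,\mathsf ku+\mathsf k\,\db u=u\qquad(q\geq1).$$

Represent a class in $H^1(\Mb,\E(w))$, by means of a partition of unity, as a closed equivariant $(0,1)$-form $a$. On each polydisc we have $a=\db u_\nu$, where $u_\nu$ is a smooth section of $\E(w)$. Then $\chi a\in\mathcal B^1$ and $\Pi\db(\chi a)=0$, so $\Pi\mathsf k\db(\chi a)=0$. Hence $a=\db u$ with $u=\Pi\mathsf k(\chi a)$.

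Each $u-u_\nu$ is holomorphic and satisfies the bound (\ref{L1}), so it has order $\geq w(S)-2\eta$ along $S$. The possible exponents form a discrete set. For small $\eta$, therefore, $u-u_\nu$ is a section of $\E(w)$, and the class is zero. This proves Theorem \ref{vanish}.\hfill$\Box$

\section{Blocks with prescribed singularities}

From now on we fix $c>1$ and put $d_0=K+8$. All labels will have weight at least $d_0$.

\subsection{Virasoro sewing}

By the Kac determinant formula \cite{KR}, the Virasoro Verma modules of central charge $c$ and positive weight are irreducible, and so is the vacuum module. For a label $(X,d)$, let $M(X,d)$ be the Verma module generated by $X$ with $L(0)=h$. Its Shapovalov form is invertible, since $h-d$ is nilpotent. The Ward identities extend every block uniquely to descendants \cite{BPZ}.

For $d\geq d_0$, a {\em coefficient of weight $d$} along $S$ is a function of two sets of variables. It is a block in the points of $S$ and an extra point of weight $d$, and also a block in the points of $S^c$ and an extra point of weight $d$. A coefficient of weight $0$ is a finite sum of products of a block on $S$ and a block on $S^c$.

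Given a coefficient $\Phi$, insert dual bases of descendants at the two extra points, using the vacuum module if $d=0$. This is the usual sewing \cite{BPZ,TUY}. It produces a formal block $\star\Phi$ along $D_S$ with leading coefficient $\Phi$. Sewing is symmetric in $S$ and $S^c$ and is compatible with the insertion of descendants. Its formulas are rational in the weights, so they also apply to the commuting operators $h$.

A block $F$ is {\em regular} along $S$ if its expansion has the form
$$F=\star\Delta_{S,0}F+\sum_{d\geq d_0}\star\Delta_{S,d}F .$$
The coefficients $\Delta_{S,d}F$ are then unique. If $F$ agrees with a sewn term of weight $0$ up to order $d_0$, it is regular along $S$, as one sees by subtracting leading terms one at a time. If $S$ or $S^c$ has at most one element, every block is regular along $S$ and the sum has a single term. We call $F$ {\em regular} if it is regular along every $S$.

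\begin{lemma}\label{commute}
Let $F$ be regular, and let $S$ and $T$ be disjoint. Then $\Delta_{S,d}F$ is regular along $T$, and $\Delta_{T,d'}\Delta_{S,d}F=\Delta_{S,d}\Delta_{T,d'}F$.
\end{lemma}

\begin{proof}
The two sewing operations commute. On a term of weight $d$ along $S$, centred at $x$, the Ward operator of a vector field $\xi$ acts as $\xi(x)\partial_x+\xi'(x)h$ plus operators that raise the weight. So sewing along $T$ does not lower the order along $S$, and it acts on the leading coefficient along $S$ again as sewing along $T$.

Suppose that $\Delta_{S,l}F$ is regular along $T$ for all $l<d$. The series $F-\sum_{l<d}\star\Delta_{S,l}F$ has order $\geq d$ along $S$. Its expansion along $T$ is $\sum_{d'}\star\Phi_{d'}$, where
$$\Phi_{d'}=\Delta_{T,d'}F-\sum_{l<d}\star\Delta_{T,d'}\Delta_{S,l}F .$$
By induction on $d'$, each $\Phi_{d'}$ has order $\geq d$ along $S$. Take the terms of weight $d$, noting that coefficients of weight $0$ remain sums of products. We find that $\Delta_{S,d}F$ is regular along $T$, and that $\Delta_{T,d'}\Delta_{S,d}F$ is the term of weight $d$ of $\Phi_{d'}$. Letting $d$ tend to infinity gives $\Delta_{T,d'}F=\sum_l\star\Delta_{T,d'}\Delta_{S,l}F$.
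\end{proof}

Two boundary divisors meet only if they can be written as $D_S$ and $D_T$ with $S,T$ disjoint. So the lemma covers all intersections.

\subsection{Interpolation}

The {\em mass} of a set $S$ of weighted points is $m_S=\sum_{i\in S}e^{d_i}$. The {\em standard cutoff} is given by $w(\{i\})=d_i$ and, on splits, by
$$w(S)=\log\min(m_S,m_{S^c}).$$

\begin{lemma}\label{ample}
For any real weights $d_i\geq d_0$, the class $[w]-K\kappa$ is ample.
\end{lemma}

\begin{proof}
We first show that $[v]$ is nef whenever $v$ takes values in $[6,8]$. Each $\psi_i$ is an effective sum of boundary divisors, and
$$\sum\psi_i=\sum\frac{|S|\,|S^c|}{n-1}D_S,$$
where every coefficient is at least $\frac43$. So $[v]$ is an effective sum of boundary divisors. Its restriction to $D_S$ is a sum of two classes of the same form, and nefness follows by induction on $n$.

For $J\subset A$, let $v_J(S)$ be $1$ if $J$ meets both $S$ and $S^c$, and $0$ otherwise. For $|J|\geq4$, the class $[v_J]$ is the pullback of $\kappa$ from $\Mb_{0,J}$. For $|J|\leq3$ it is zero, by (\ref{keel}). So it is always nef. Let $J$ contain each $i$ independently with probability $1-\exp(-te^{d_i})$. Averaging, and then integrating over $t$, shows that $[\nu]$ is nef, where $b=e^{d_0}$ and
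$$\nu(S)=\int_0^\infty(1-e^{-tm_S})(1-e^{-tm_{S^c}})e^{-bt}\,\frac{dt}t=\log\frac{(b+m_S)(b+m_{S^c})}{b(b+m_A)} .$$
Since $m_S,m_{S^c}\geq b$, we have $\log\min(m_S,m_{S^c})=d_0+\nu(S)+\epsilon(S)$ with $|\epsilon|\leq\log2$. Therefore $[w]-K\kappa$ is the sum of $[\nu]$, $[7+\epsilon]$, $\kappa$ and a nonnegative combination of the $\psi_i$.
\end{proof}

\begin{proposition}\label{interp}
Suppose that $[w]-K\kappa$ is ample and that $w(S)\geq d_0$ for all $S$. For each split $S$ and each weight $d<w(S)$, let $\Phi_{S,d}$ be a regular coefficient. Assume that
$$\Delta_{T,d'}\Phi_{S,d}=\Delta_{S,d}\Phi_{T,d'}$$
whenever $S,T$ are disjoint and $D_S\neq D_T$. Then there is a regular block $F$ with $\Delta_{S,d}F=\Phi_{S,d}$ for all $d<w(S)$.
\end{proposition}

\begin{proof}
The series $\sum_{d<w(S)}\star\Phi_{S,d}$ defines a polar part along $D_S$, modulo order $w(S)$. Near a point of $\Mb$, expand these polar parts in the equations of all the boundary divisors through the point. By hypothesis, two of them agree on the monomials that both prescribe. Inclusion and exclusion therefore gives a local meromorphic section with all these polar parts, and it is unique modulo $\E(w)$. We obtain a global section of the quotient of the sheaf of meromorphic blocks by $\E(w)$. It lifts to a block by Theorem \ref{vanish}.
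\end{proof}

\section{Construction of the algebra}

We now prove Theorem \ref{main1}. Let $W$ be the discrete set of all $d\geq d_0$ with $\CC^{(d)}\neq0$. For $d\in W$, let $Z_d$ be the direct sum of four copies of each indecomposable projective in $\CC^{(d)}$. We shall construct objects $Q_d\in\CC^{(d)}$ of primary fields, together with all their correlation functions.

A {\em word} is a finite set $A$ with weights $d_i\in W$, and the letter $i$ carries the label $(Q_{d_i},d_i)$. Write $A+d$ for $A$ with one more letter of weight $d$, and put $A+0=A$. Since $e$ is transcendental, two words of equal mass are isomorphic.

We seek regular blocks $F_A$, compatible with isomorphisms of words, such that $F_\emptyset=1$ and $F_{\{d,d\}}$ is a nondegenerate pairing on $Q_d$. Place the last point at infinity and use this pairing. Then $F_{S+d}$ becomes a function $\mu_{S,d}$ with values in $\Hom(Q_S,Q_d)$, where $Q_S=\bigotimes_{i\in S}Q_{d_i}$ and $Q_0=\1$. The blocks should satisfy the factorization identities
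$$I(A,S,d):\qquad \Delta_{S,d}F_A=F_{S^c+d}\circ\mu_{S,d}.$$
This identity is symmetric in $S$ and $S^c$. It is automatic if one of them has at most one element. Its {\em cost} is
$$\max(m_S,e^d)+\max(m_{S^c},e^d),$$
which bounds the masses of the words occurring in it. A word $B$ is {\em $d$-light} if $m_B<e^d$. There are finitely many such words, and their letters have weights less than $d$.

\begin{proposition}\label{system}
Such objects $Q_d$ and blocks $F_A$ exist, with $Z_d$ a direct summand of $Q_d$.
\end{proposition}

\begin{proof}
We use induction on a real parameter $M$, which runs through the masses of words. At stage $M$, the objects $Q_d$ with $2e^d\leq M$ are defined. So are the blocks $F_A$ for the words in these letters with $m_A\leq M$. Every identity of cost at most $M$ in these letters holds.

\medskip
\noindent{\em Case 1: $M=2e^d$.} Let $Y\in\CC^{(d)}$. An {\em admissible family} with values in $Y$ assigns to each $d$-light word $B$ a regular block $G_B$ with an extra point $(Y^*,d)$ at infinity. It must be compatible with isomorphisms of words, and must satisfy
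\begin{equation}\label{adm}
\Delta_{T,l}G_B=G_{(B\setminus T)+l}\circ\mu_{T,l}\qquad\text{if }\ \max(m_T,e^l)+m_{B\setminus T}<e^d .
\end{equation}
If a family vanishes on all words of mass less than $m_B$, then $G_B$ has order $\geq\log m_T$ along each split given by $T\subset B$. It is thus a global section of a coherent sheaf. So the admissible families form a finite-dimensional space. This space is a left exact functor of $Y$, and is therefore represented by an object $U_d\in\CC^{(d)}$. Let $(\pi_B)$ be the universal family. We shall use the following consequence repeatedly:
\begin{equation}\label{principle}
\text{a morphism out of $U_d$ is determined by its composites with all the $\pi_B$.}
\end{equation}

Let $A'$ be a $d$-light word. The family $B\mapsto\Delta_{B,d}F_{B\sqcup A'}$ is admissible, with values in the $\CC^{(d)}$-component of $Q_{A'}^*$. Indeed, (\ref{adm}) follows by applying $\Delta_{A',d}$ to $I(B\sqcup A',T,l)$ and using Lemma \ref{commute}, and this identity has cost less than $2e^d$. By symmetry the family is also admissible in $A'$. Hence there is a symmetric pairing $\gamma$ on $U_d$ with
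$$\Delta_{B,d}F_{B\sqcup A'}=\gamma\circ(\pi_B\otimes\pi_{A'}).$$

Put
$$Q_d=U_d\oplus U_d^*\oplus Z_d\oplus Z_d^* .$$
Pair $U_d$ with itself by $\gamma$, pair $U_d$ with $U_d^*$ and $Z_d$ with $Z_d^*$ by evaluation, and let all other pairings be zero. The resulting pairing is nondegenerate, whatever $\gamma$ may be. For $d$-light $B$, define $F_{B+d}$ by $\mu_{B,d}=\pi_B$. The new identities of cost at most $2e^d$ are the defining property of $\gamma$ and the relations (\ref{adm}) for $\pi$. We call $U_d^*\oplus Z_d\oplus Z_d^*$ the {\em generating part} of $Q_d$.

\medskip
\noindent{\em Case 2: $M=m_A$, with $M>2e^{d_i}$ for all $i\in A$.} The nontrivial identities of cost $M$ are of two kinds:
\begin{enumerate}[{(a)}]
\item $I(A,S,l)$, where $e^l<\min(m_S,m_{S^c})$;
\item $I(B\sqcup A',B,d_i)$, where $i\in A$, $A'=A\setminus i$ and $B$ is $d_i$-light.
\end{enumerate}

As in Case 1, the family $B\mapsto\Delta_{B,d_i}F_{B\sqcup A'}$ is admissible, because the identities needed have cost less than $e^{d_i}+m_{A'}=M$. So it defines a block $F^{(i)}$ on the summand of $Q_A$ which has $U_{d_i}$ in position $i$. Condition (b) says that $F_A=F^{(i)}$ on this summand.

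The blocks $F^{(i)}$ and $F^{(j)}$ agree on their common summand. Indeed, composing either of them with $\pi_B$ at $i$ and $\pi_{B'}$ at $j$ gives $\Delta_{B,d_i}\Delta_{B',d_j}$ of the block of $B\sqcup B'\sqcup(A\setminus\{i,j\})$. This uses identities of cost less than $M$, and we conclude by (\ref{principle}).

Each $F^{(i)}$ is regular and satisfies (a). To see this, take $i\in S$ and compose with $\pi_B$. By Lemma \ref{commute}, the claim reduces to the two identities
$$I(B\sqcup A',S^c,l)\qquad\text{and}\qquad I\big((B\sqcup(S\setminus i))+l,\,B,\,d_i\big).$$
Both have cost less than $M$, and (\ref{principle}) applies again.

It remains to define $F_A$ on the tensor product of the generating parts, subject to (a). If $|A|\leq3$ there is no condition, and we take zero. Otherwise put $\Phi_{S,l}=F_{S^c+l}\circ\mu_{S,l}$ for $l<w(S)$, where $w$ is the standard cutoff. Let $S,T$ be disjoint, with nonempty complement $J$. The identity $I((J\sqcup T)+l,T,l')$ has cost less than $M$, so
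$$\Delta_{T,l'}\Phi_{S,l}=F_{J+l+l'}\circ(\mu_{S,l}\otimes\mu_{T,l'}).$$
This expression is symmetric in $S$ and $T$. Lemma \ref{ample} and Proposition \ref{interp} give a block with the coefficients $\Phi_{S,l}$. We average it over the automorphisms of $A$.
\end{proof}

\begin{remark}\label{free}
Case 2 also constructs admissible families of weight $d$. Treat $G_B$ as the block of $B$ together with one extra letter of weight $d$, which lies in the generating part. The argument is unchanged, since that letter is never replaced by a word. In particular, on the generating parts of two-letter words the $G_B$ may be chosen freely, subject to symmetry. A family with values in $Y$ is a morphism $Y^*\to U_d^*\subset Q_d$, and its blocks with $d$-light words are the $G_B$.
\end{remark}

\noindent{\bf Proof of Theorem \ref{main1}.} Let $\A$ be the direct sum of the Virasoro vacuum module and the modules $M(Q_d,d)$ for $d\in W$. Each $\A_d$ is an object of $\CC$, and $\A_0=\1$. The Ward identities extend the $F_A$ to blocks on all of $\A$, and the two-point block is a nondegenerate pairing. Define $Y(z)$ by the three-point block at $\infty,z,0$.

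The vacuum, Virasoro and derivative axioms are instances of the Ward identities. By the identities $I(A,S,d)$, products and iterates of $Y$ are the expansions of the corresponding blocks along boundary divisors. They therefore converge in the usual domains to branches of a single function. Compatibility with isomorphisms of words gives axiom (3) of Definition \ref{def-voa}, and also the invariance of the pairing.

A nonzero ideal pairs nontrivially with $\A$. So it contains $\A_0=\1$ and equals $\A$. Finally, $\A$ contains all the $Z_d$ as direct summands.\hfill$\Box$

\section{The semisimple case}

In this section $\CC$ is a ribbon fusion category and $\A$ is the algebra just constructed. For simple $X$, the primary vectors of weight $d\geq d_0$ in $M_X$ form the space $M_X[d]=\Hom(X,Q_d)$. The vectors in $\Hom(X,Z_d)$ are called {\em seeds}. The pairing identifies $M_{X^*}$ with the contragredient of $M_X$. In particular $V$ is self-dual, and it is simple because $V_0=\C\1$.

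\begin{lemma}\label{irred}
For simple $X$, the $V$-module $M_X$ is irreducible.
\end{lemma}

\begin{proof}
We may assume $X\neq\1$. Suppose that $M_X$ has a nonzero proper submodule. Choose a nonzero primary vector $a$ in it, and a nonzero primary vector $b^*\in M_{X^*}$ orthogonal to it. Choose primaries $a^*$ and $b$ with $(a^*,a)=(b^*,b)=1$.

Evaluate the block $F(a^*,a,b^*,b)$ on the morphism $\1\to X^*\otimes X\otimes X^*\otimes X$ which joins the two inner factors and the two outer factors. Its expansion along $\{a,b^*\}$ involves only the blocks $F(v,a,b^*)$ with $v\in V$, and these vanish. So the function is zero. But its term of weight $0$ along $\{a^*,a\}$ is a nonzero multiple of $\dim X$, which is nonzero.
\end{proof}

To determine the intertwining operators, fix simple objects $X_0,X_1,X_2$ with $X_0\neq\1$. An intertwining operator of type $\binom{M_{X_2^*}}{M_{X_1}\,M_{X_0}}$ is the same thing as a $V$-invariant trilinear form $\lambda$ on the $M_{X_i}$, placed at $0,1,\infty$. Each $f\in\Hom(\1,X_0\otimes X_1\otimes X_2)$ gives such a form $\lambda_f$, by evaluating the three-point block on $f$. We shall show that there are no others.

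Fix two-dimensional spaces $\mathfrak b_1\subset M_{X_1}$ and $\mathfrak b_2\subset M_{X_2}$ of seeds, with different weights $h_1$ and $h_2$. Remark \ref{free} gives the following for all large $k$:
\begin{equation}\label{indep}
\begin{minipage}{0.85\textwidth}
the blocks $F(a,x,y)$, for $x,y\in\mathfrak b_1\oplus\mathfrak b_2$, can be prescribed by a choice of $a\in M_{X_0}[k]$, subject only to bilinearity and symmetry in $x,y$.
\end{minipage}
\end{equation}
In particular $f\mapsto\lambda_f$ is injective.

Let $b_0\in M_{X_0}$ be a seed of weight $h_0$, and let $b_1\in\mathfrak b_1$ and $b_2\in\mathfrak b_2$. Assume that these three vectors are linearly independent. Let $j<k$ with $k\geq h_0+3\max(h_1,h_2)+1$, and let $N$ be an integer for which
$$q=\tfrac12(N+k-h_0-1)$$
is an integer. For $x,y\in\{b_1,b_2\}$, let $\mathcal V_{xy}(t)=1+\cdots$ be the Virasoro four-point block with intermediate weight $j$. Its external weights are $N$ at $t$, $h_0$ at $0$, and those of $x,y$ at $1,\infty$. Let $\beta_{xy}$ be the coefficient of $t^{k-j}$ in $(1-t)^q\mathcal V_{xy}(t)$, and write $\beta=\beta_{b_1b_2}$.

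\begin{lemma}\label{relation}
Let $N$ be sufficiently large. Suppose that $a_j\in M_{X_0}[j]$ is orthogonal to $b_0,b_1,b_2$, that $a_k\in M_{X_0}[k]$, and that
\begin{equation}\label{obstr}
F(a_k,x,y)+\beta_{xy}F(a_j,x,y)=0\qquad\text{for }(x,y)=(b_1,b_1),\,(b_1,b_2),\,(b_2,b_2).
\end{equation}
Then $\lambda(a_k+\beta a_j,b_1,b_2)=0$ for every invariant form $\lambda$.
\end{lemma}

\begin{proof}
We construct a primary vector $v\in V$ of weight $N$ with two properties. First, $Y(v,t)b_1$ and $Y(v,t)b_2$ have poles of order at most $q$. Second, the primary components of weight at most $k$ in $Y(v,t)b_0$ are exactly $a_j$ and $a_k$. Put $p=2N-2-2q$. The rational differential
$$t^p(1-t)^q\,\lambda(Y(v,t)b_0,b_1,b_2)\,dt$$
then has no pole except at $0$. Its residue there is $\lambda(a_k+\beta a_j,b_1,b_2)$, which must therefore vanish.

We obtain $v$ from an admissible family $G$ of weight $N$ with values in $\1$. The two properties prescribe the two-letter blocks of $G$ on $Q_l\otimes b_i$ for $l<t_i$, where
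$$t_0=k+1,\qquad t_i=N+h_i-q\leq\tfrac12(N-h_i)\quad(i=1,2).$$
These prescriptions agree where they overlap, because $a_j$ is orthogonal to the $b_i$. Decompose the generating parts into simple objects, among them $b_0,b_1,b_2$. We call these three {\em special}.

Run the induction of Remark \ref{free} with one change. For a special letter $i$ of $B$ and $l<t_i$, impose (\ref{adm}) for $T=B\setminus i$, with the prescribed two-letter block, as soon as $G_B$ is constructed. By (\ref{principle}), this forces the prescribed values on $U_l$. On the summands of $Q_B$ that contain some $U_d$, the new conditions follow from those for lighter words, as before. The divisor $D_{B\setminus i}$ meets only the $D_T$ with $T\subset B\setminus i$. Compatibility there also follows from the new conditions for lighter words. So only the existence of $G_B$ on generating parts, for $|B|\geq3$, has to be checked.

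Apply Lemma \ref{ample} with weight $\log m_B$ at infinity. Our class differs from the one in that lemma by
\begin{equation}\label{extra}
N'\psi_\infty-\sum_ir_iD_{B\setminus i},\qquad N'=N-\log m_B .
\end{equation}
Here $r_i=\max(0,t_i-\log m_{B\setminus i})$ for special letters, and $r_i=0$ for the others. We have $r_i\leq N'/2$. For $b_1$ and $b_2$ this follows from $m_B\leq e^{h_i}m_{B\setminus i}^2$. For $b_0$ it holds for large $N$, since $r_i>0$ bounds $m_B$.

Let $|B|\geq4$. The class $\psi_\infty$ gives Kapranov's map to the projective space of the differences $z_i-z_j$ \cite{Ka}. The $D_{B\setminus i}$ are the disjoint exceptional divisors over the points where all but one of the $z_i$ coincide. The quadrics $(z_i-z_j)(z_k-z_l)$ with distinct indices generate the ideal of these points, so $2\psi_\infty-\sum D_{B\setminus i}$ is nef. Hence (\ref{extra}) is nonnegative on every curve not contained in some $D_{B\setminus i}$. On $D_{B\setminus i}$ it restricts to $r_i$ times a cotangent class. So it is nef, and Proposition \ref{interp} applies.

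Let $|B|=3$. Then (\ref{extra}) is nef if $\sum r_i\leq N'$. For large $N$ this holds unless all three letters are special and $b_0$ occurs at most once. If $b_0$ does not occur, take $G_B=0$. Otherwise $B=\{b_0,x,y\}$, and we need a rational function of the position $t$ of $v$. Its poles at $x$ and $y$ must have order at most $q$, and its polar part at $0$ is prescribed modulo $t^{-p}$. Since $p+2q=2N-2$, the only obstruction is the residue against $t^p(1-t)^q\,dt$. This residue is the left side of (\ref{obstr}).
\end{proof}

\begin{proposition}\label{full}
Every invariant form $\lambda$ equals $\lambda_f$ for a unique $f$.
\end{proposition}

\begin{proof}
{\em Step 1.} Take $a_j=0$ in Lemma \ref{relation}. For large $k$, the functional $\lambda(\cdot,b_1,b_2)$ on $M_{X_0}[k]$ is then a linear combination of components of $F(\cdot,b_1,b_1)$, $F(\cdot,b_1,b_2)$ and $F(\cdot,b_2,b_2)$. By (\ref{indep}), each of the three parts is bilinear in $(b_1,b_2)$.

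A linear map on the two-dimensional space $\mathfrak b_1$ that sends every $b_1$ to a tensor multiple of $b_1\otimes b_1$ is zero. So the first part vanishes, and likewise the third. In the same way, the coefficient of $b_1\otimes b_2$ in the second part is constant. Thus $\lambda=\lambda_{f_k}$ on $M_{X_0}[k]\times\mathfrak b_1\times\mathfrak b_2$ for some $f_k$.

{\em Step 2.} Keep $b_0$ fixed and take $j=k-1$. From
$$\mathcal V_{b_1b_2}(t)=1+\frac{(j+N-h_0)(j+h_1-h_2)}{2j}\,t+\cdots$$
we get $\beta=q(h_1-h_2)/(k-1)\neq0$. By (\ref{indep}), we may choose $a_j$ with $F(a_j,b_1,b_2)$ arbitrary and $F(a_j,b_1,b_1)=F(a_j,b_2,b_2)=0$, and then choose $a_k$ to satisfy (\ref{obstr}). Lemma \ref{relation} gives $f_{k-1}=f_k$. So $f_k=f$ for all large $k$. Put $\lambda'=\lambda-\lambda_f$.

{\em Step 3.} Let $a_j$ be any primary vector orthogonal to $b_1$ and $b_2$. Choose a seed $b_0$ of weight $h_0=j$ which is orthogonal to $a_j$ and independent of $b_1,b_2$. Take $k$ large with $k-j$ even, and take $N$ odd.

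The number $\beta$ is a polynomial in $N$. At $N=0$ we have $\mathcal V_{b_1b_2}=1$, since $h_0=j$. There $\beta=\binom{(k-j-1)/2}{k-j}$, which is nonzero because $(k-j-1)/2$ is not an integer. So $\beta\neq0$ for large odd $N$.

As $k-j$ is even, the blocks $F(a_j,x,x)$ and $F(a_k,x,x)$ obey the same symmetry condition. So (\ref{indep}) provides an $a_k$ satisfying (\ref{obstr}). Lemma \ref{relation} and Step 2 now give $\lambda'(a_j,b_1,b_2)=0$.

{\em Step 4.} On primary vectors we therefore have
$$\lambda'(a,b_1,b_2)=\alpha_1\,(a,b_1)+\alpha_2\,(a,b_2).$$
By bilinearity, $\alpha_1$ is a linear function of $b_2$ alone, and $\alpha_2$ is a linear function of $b_1$ alone. Choose nonzero $b_1,b_2$ in their kernels. Then $\lambda'(\cdot,b_1,b_2)$ vanishes on all primary vectors, and hence on $M_{X_0}$.

By invariance, the same holds after any modes of $V$ are applied to $b_1$ and $b_2$. Indeed, one uses test functions with prescribed jets at $1$ and $\infty$ and an arbitrary pole at $0$. Lemma \ref{irred} now gives $\lambda'=0$.
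\end{proof}

\noindent{\bf Proof of Theorem \ref{main2}.} Spaces of intertwining operators are symmetric in their three modules \cite{FHL}. So (2) follows from Proposition \ref{full} unless all three objects are $\1$, and in that case it follows from the simplicity of $V$. Taking $X=\1$ in (2) shows that the $M_Y$ are inequivalent. With Lemma \ref{irred}, this proves (1).

By (2), the module $M_{X\otimes Y}$ with the operator $\mathcal Y_{\rm id}$ of (\ref{intertw}) is the tensor product of $M_X$ and $M_Y$ in the category of the $M_Z$. All products and iterates of intertwining operators are expansions of blocks, so they converge. By axioms (2) and (3) of Definition \ref{def-voa}, the associativity and braiding isomorphisms of \cite{HLZ} are induced by those of $\CC$. Also $e^{2\pi iL(0)}$ is induced by $\theta$. Thus $X\mapsto M_X$ is a contravariant ribbon equivalence, and $X\mapsto M_{X^*}$ is the equivalence required in (3).\hfill$\Box$

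\medskip
We close with two applications.

\medskip
\noindent{\bf Application I.} A finite-dimensional Hopf algebra is a Hopf subalgebra of its Drinfeld double. The double is in turn a Hopf subalgebra of a finite-dimensional ribbon Hopf algebra \cite{RT}. A module containing all the indecomposable projectives is faithful. Theorems \ref{main1} and \ref{main2} therefore give the following answers to the two problems of \cite{DRY} for braided actions.

\begin{corollary}
\begin{enumerate}[{(1)}]
\item Every finite-dimensional Hopf algebra acts faithfully, in the sense of (\ref{hopf}), on a simple braided vertex operator algebra of CFT type.
\item Let $H$ be a semisimple ribbon Hopf algebra, for example the double of any semisimple Hopf algebra, and let $W_i$ be its irreducible modules. Then $H$ acts on such an algebra $\A$ with
$$\A=\bigoplus_iW_i\otimes M_i .$$
The fixed point algebra $\A^H$ is an ordinary simple vertex operator algebra. The $M_i$ are nonzero, irreducible and inequivalent $\A^H$-modules, and their fusion rules are those of the $W_i$.
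\end{enumerate}
\end{corollary}

\noindent{\bf Application II.} Let $\mathcal F$ be a spherical fusion category. Its center $\CC$ is modular. It contains a connected \'etale algebra $L$, with trivial twist, whose category of modules is $\mathcal F$ \cite{DMNO}. By (\ref{intertw}), the multiplication of $L$ makes $M_{L^*}$ an ordinary vertex operator algebra of CFT type containing $V$. It is simple, because the Frobenius form of $L$ gives it a nondegenerate invariant form.

\begin{corollary}
For every spherical fusion category $\mathcal F$ there is an extension $V\subset\widetilde V$ of simple vertex operator algebras of CFT type with the following property. The $\widetilde V$-modules, not necessarily local, in the tensor category of Theorem \ref{main2} form a category equivalent to $\mathcal F$.
\end{corollary}

\end{document}
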